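# Springer fibres are pure Tate in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Springer fibre has a pure Tate rational motive, with no restriction on the characteristic. This holds for elements of a reductive group, of its Lie algebra and of the dual Lie algebra, and the proof is case-free. In particular, Springer fibres have pure cohomology in bad characteristic, which solves a problem posed by Lusztig. The proof constructs a tilting bundle on the Grothendieck resolution in all characteristics. By a separate argument we obtain pure Tateness over $\mathbb Z[1/p]$ for nilpotent elements whenever $p\ge5$.

## 1. Introduction

Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic $p\geq 0$, with Lie algebra $\mathfrak g$ and flag variety $\mathcal B$. For $v$ in $G$, $\mathfrak g$ or $\mathfrak g^*$, the Springer fibre $\mathcal B_v$ is the variety of Borel subgroups $B$ such that, respectively, $v\in B$, $v\in\operatorname{Lie}B$, or $v$ vanishes on the Lie algebra of the unipotent radical of $B$.

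Write $\{n\}=(n)[2n]$. A motive in $DM(k,\Lambda)$ is *pure Tate* if it is a finite direct sum of motives $\Lambda\{n\}$.

### Previously known results

- Over $\mathbb C$, De Concini, Lusztig and Procesi [DLP] proved that the homology of a Springer fibre is even, torsion-free and algebraic. Exceptional groups are treated case by case. For classical groups in good characteristic there are affine pavings [J, Theorem 11.22].
- Eberhardt [E] proved that $M(\mathcal B_e)$ is pure Tate for nilpotent $e$ in characteristic $0$. He proved the same over $\mathbb Z[1/p]$ if $p$ is good for the classical factors and $p>3(h+1)$ for each exceptional factor, $h$ being its Coxeter number. For $E_8$ this means $p>93$. The later work [ES] retains a restriction on $p$.
- Springer [S] proved purity of the $\ell$-adic cohomology in good characteristic. Lusztig [L, §0.1] posed the problem of purity for unipotent elements in bad characteristic, and solved it in a number of cases.
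- For $p>h$, the Grothendieck group of a Springer fibre is free [BMR], and the Grothendieck resolution has a tilting bundle [BM].
- For good $p$, dominant line bundles on $T^*\mathcal B$ have no higher cohomology [KLT]. The related non-equivariant Ext-vanishing of [MR] also assumes that $p$ is good.

### New results

Let $K'_i$ denote the $K$-theory of coherent sheaves.

**Theorem A.** *Let $p$ be arbitrary, and let $v$ be any element of $G$, $\mathfrak g$ or $\mathfrak g^*$.*

1. *The motive $M(\mathcal B_v)\in DM(k,\mathbb Q)$ is pure Tate.*
2. *The group $K'_0(\mathcal B_v)$ is free abelian of finite rank. For every smooth affine variety $S$, the product map $K'_0(\mathcal B_v)\otimes K_i(S)\to K'_i(\mathcal B_v\times S)$ is bijective.*

By $\ell$-adic realisation, $H^{\rm odd}(\mathcal B_v,\mathbb Q_\ell)=0$ and the cycle map from $CH_*(\mathcal B_v)\otimes\mathbb Q_\ell$ to homology is bijective. Over $\overline{\mathbb F}_p$, the Frobenius of a sufficiently large field $\mathbb F_q$ therefore acts on $H^{2i}$ by $q^i$. This solves Lusztig's problem for all groups and all primes.

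The formality theorem of [E, ES] requires only pure Tate rational motives of the fibres and finiteness of the number of orbits. The latter holds for all $p$ [HS]. So Theorem A also removes the restriction on $p$ from the proof of the motivic derived Springer correspondence.

**Theorem B.** *Suppose that $p\ge5$, or that $p=3$ and $G$ has no factor of type $G_2$ or $E_8$. Then $M(\mathcal B_e)\in DM(k,\mathbb Z[1/p])$ is pure Tate for every nilpotent $e\in\mathfrak g$.*

Theorem A follows from the next result. The varieties $X$ are defined in §2.

**Theorem C.** *Let $p$ be arbitrary, and let $X$ be any of the three Grothendieck resolutions.*

1. *We have $H^{>0}(X,\mathcal O(\lambda))=0$ for all dominant $\lambda$. The same holds on $T^*\mathcal B$.*
2. *There is a vector bundle $\mathcal E$ on $X$ that generates $D^b\mathrm{Coh}(X)$ and satisfies $\operatorname{Ext}^{>0}(\mathcal E,\mathcal E)=0$.*

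The braid group action we use is due to Bezrukavnikov and Riche [BR] in the Lie algebra setting. The construction of tilting objects by reflection functors comes from [BM], Dodd [Do] and Mautner–Riche [MR]. The new step is the proof of C(1): a class of complexes of uniformly bounded amplitude turns out to contain tensor squares, which forces the amplitude to be zero.

We do not construct affine pavings. For the primes excluded in Theorem B, our integral result is the $K$-theoretic statement A(2).

## 2. Three Grothendieck resolutions

In §§2–5, $G$ is semisimple and simply connected, and all functors are derived. Fix $T\subset B$ with the roots of $B$ negative, so that $\mathcal O(\rho)$ is ample on $\mathcal B$. Let $W$ be the Weyl group. For a simple reflection $s$, let $P_s\supset B$ be the minimal parabolic. Let $\mathfrak n,\mathfrak n_s$ be the Lie algebras of the unipotent radicals of $B,P_s$. We treat three cases together.

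| $V$ | $V_B$ | $V_s$ | $V_T$ | $j_\alpha\in k[V_T]$ |
|---|---|---|---|---|
| $G$ | $B$ | $P_s$ | $T$ | $1-e^{-\alpha}$ |
| $\mathfrak g_{\rm ad}$ | $\mathfrak b_{\rm ad}$ | $\mathfrak p_{s,\rm ad}$ | $\mathfrak t_{\rm ad}$ | $d\alpha$ |
| $\mathfrak g^*$ | $\mathfrak n^\perp$ | $\mathfrak n_s^\perp$ | $\mathfrak t^*$ | $d\alpha^\vee$ |

Here "ad" refers to the adjoint group. These choices ensure that $j_\alpha\ne0$ for every root $\alpha$, in every characteristic. Put
$$X=G\times^BV_B,\qquad X_s=G\times^{P_s}V_s,$$
and let $\pi:X\to V$ and $\pi_s:X\to X_s$ be the natural projective maps.

Every Springer fibre in Theorem A is a fibre of some $\pi$. Indeed, a group or Lie algebra element may be replaced by its image for the adjoint group, and a group element then lifts to the simply connected cover. A linear form may be pulled back to the Lie algebra of that cover.

Regard $j_\alpha$ and $j=\prod_{\alpha>0}j_\alpha$ as functions on $X$ through $X\to V_T$. At $v\in V_B$, the action map $\mathfrak g/\mathfrak b\to T_vV/T_vV_B$ is triangular, with diagonal entries $j_\alpha(v)$ up to units. So the ramification divisor of $\pi$ is $\operatorname{div}(j)$. Likewise, that of $\pi_s$ is $\operatorname{div}(j_\alpha)$, where $s=s_\alpha$. The relative dualising sheaves are thus trivialised by $1/j$ and $1/j_\alpha$, giving
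$$\pi^!\cong\pi^*,\qquad \pi_s^!\cong\pi_s^*.\tag{1}$$

The open set $X^\circ=\{j\neq0\}$ is $G/T\times V_T^{\rm reg}$, and $W$ acts on it over $V$. For $v\in V_T^{\rm reg}$, the fibre $\pi^{-1}(v)$ is $T$-stable and its $T$-fixed points are isolated in it. It therefore consists of those $|W|$ points. Hence $X^\circ$ is a $W$-torsor over an open subset of $V$, and is the full preimage of that subset.

## 3. The affine braid group action

We prove that the action exists in all three cases, following the line-bundle method of [BR]; see also [MR, §3]. Write $D=D^b\mathrm{Coh}(X)$ and $\theta_\lambda=\mathcal O(\lambda)\otimes-$.

### Rank one

Fix $s=s_\alpha$ and a weight $\varpi$ with $\langle\varpi,\alpha^\vee\rangle=1$. Let
$$q:\mathbb P=X\times_{G/P_s}G/B\to X$$
be the natural $\mathbb P^1$-bundle, with line bundles $\mathcal O(\mu,\nu)$. Its tautological section $\Delta$ is a divisor of class $\mathcal O(-s\varpi,\varpi)$.

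The subvariety $V_B\subset V_s$ is the zero scheme of a $B$-equivariant map $V_s\to k_\alpha$. In the group case this map is an off-diagonal matrix entry. Hence $X\times_{X_s}X\subset\mathbb P$ is a divisor of class $\mathcal O(0,\alpha)$. Write it as $\Delta+Z$, so that $Z$ has class $\mathcal O(s\varpi,-s\varpi)$. The ideal of $Z$ in $X\times_{X_s}X$ is the annihilator of the ideal of $\Delta$. In particular, $Z$ is symmetric in the two factors.

Let $R_s,T_s,T'_s$ be the functors $F\mapsto p_{1*}(\mathcal K\otimes p_2^*F)$ with respective kernels
$$\mathcal O_{\Delta+Z},\qquad\mathcal O_Z,\qquad\mathcal O_Z(-\Delta).$$
The fibre product has the expected dimension, so $R_s=\pi_s^*\pi_{s*}$. Since $\mathcal O(-Z)|_\Delta$ is trivial, there are triangles
$$F\to R_sF\to T_sF\to,\qquad T'_sF\to R_sF\to F\to .\tag{2}$$
Moreover,
$$T'_s=\theta_{s\varpi}T_s\theta_{-\varpi}.\tag{3}$$
All of this, and the next lemma, also holds $G$-equivariantly.

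**Lemma 1.**

(a) *The objects $T_s\mathcal O(\mu)$ and $T'_s\mathcal O(\mu)$ lie in the triangulated category generated by the $\mathcal O(\nu)$ with $\nu$ on the $\alpha$-string from $\mu$ to $s\mu$. Both equal $\mathcal O(\mu)$ if $s\mu=\mu$.*

(b) *If $\langle\mu,\alpha^\vee\rangle>0$, then $T'_s\mathcal O(\mu)\cong\mathcal O(s\mu)$ modulo the line bundles from the interior of that string.*

(c) *The functors $T_s$ and $T'_s$ are inverse equivalences.*

(d) *The functor $R_s$ is self-adjoint, $T_sR_s\cong R_s$, and $R\Gamma\circ T_s\cong R\Gamma$.*

*Proof.* Put $E(\nu)=q_*\mathcal O(0,\nu)$ and $n=\langle\nu,\alpha^\vee\rangle$.

- For $n\ge0$, $E(\nu)$ is filtered by the $\mathcal O(\nu-i\alpha)$ with $0\le i\le n$.
- For $n=-1$, it is zero.
- For $n\le-2$, $E(\nu)[1]$ is filtered by the $\mathcal O(\nu+i\alpha)$ with $1\le i\le-n-1$.

Resolving $\mathcal O_Z$ on $\mathbb P$ gives triangles
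$$\mathcal O(-s\varpi)\otimes E(\mu+s\varpi)\to E(\mu)\to T_s\mathcal O(\mu)\to,$$
$$E(\mu-\alpha)\to\mathcal O(s\varpi)\otimes E(\mu-\varpi)\to T'_s\mathcal O(\mu)\to .$$
These prove (a) and (b). They also give $T_s\mathcal O(s\varpi)=\mathcal O(\varpi)$ and $T'_s\mathcal O(\varpi)=\mathcal O(s\varpi)$.

By the adjunction formula, $\omega_{Z/X}=\mathcal O_Z(-\Delta)$. Together with the symmetry of $Z$, this shows that $T'_s$ is right adjoint to $T_s$. On $\mathcal O$ and on $\mathcal O(s\varpi)$, the unit of adjunction is an endomorphism of a line bundle, hence a function on $X$.

This function is invertible where $\pi_s$ is finite, since there both projections $Z\to X$ are isomorphisms. The remaining locus has codimension at least two, because $P_sv\subset V_B$ forces both $v\in V_B\cap sV_B$ and $j_\alpha(v)=0$. So the function is invertible everywhere. The two line bundles generate locally over $X_s$, so the unit is an isomorphism. The same argument with $\mathcal O$ and $\mathcal O(\varpi)$ treats the counit. This proves (c).

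In (d), self-adjointness follows from (1). The other two assertions follow from $T_s\mathcal O=\mathcal O$, using the projection formula and (c). ∎

### Braid relations

**Lemma 2.** *The functors $T_s$ satisfy the braid relations of $W$, up to isomorphism.*

*Proof.* Let $\lambda$ be dominant and let $Q$ be the root lattice. Let $\mathcal C\subset D^b\mathrm{Coh}^G(X)$ be the triangulated subcategory generated by the $\mathcal O(\mu)$ with
$$\mu\in\big(\operatorname{conv}(W\lambda)\cap(\lambda+Q)\big)\smallsetminus W\lambda .$$
By Lemma 1(a), the functors $T_s^{\pm1}$ preserve $\mathcal C$. Hence they preserve its right orthogonal $\mathcal C^\perp$.

For such $\mu$,
$$\operatorname{Ext}_G^*(\mathcal O(\mu),\mathcal O(\lambda))=H^*(B,k[V_B]\otimes k_{\lambda-\mu})=0 .$$
Indeed, every $T$-weight in the Hochschild complex of the unipotent radical of $B$ is a nonempty sum of positive roots. Thus $\mathcal O(\lambda)\in\mathcal C^\perp$.

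For a reduced expression $w=s_n\cdots s_1$, the object $T_{s_n}^{-1}\cdots T_{s_1}^{-1}\mathcal O(\lambda)$ lies in $\mathcal C^\perp$. By Lemma 1(a,b), it is isomorphic to $\mathcal O(w\lambda)$ modulo $\mathcal C$. Since $\mathcal C^\perp$ embeds fully faithfully in the Verdier quotient, this object depends only on $w$ and $\lambda$.

Now forget equivariance. Comparing two reduced expressions gives an autoequivalence $\Phi$ with $\Phi\mathcal O(\lambda)\cong\mathcal O(\lambda)$ for all dominant $\lambda$. Its kernel $\mathcal P$ is supported on $X\times_VX$, and over $X^\circ$ it is the structure sheaf of the diagonal.

For a closed point $x$, the complex $\Phi k_x$ has proper support, and $R\mathrm{Hom}(\mathcal O(n\rho),\Phi k_x)=k$ for all $n\ge0$. By Serre duality and Serre vanishing, its Grothendieck dual is a sheaf of length one. Hence so is $\Phi k_x$.

By [Hu, Lemma 3.31], $\mathcal P$ is a sheaf flat over the source copy of $X$. Its support is finite over $X$, and its direct image there is a line bundle. The ideal of the diagonal kills $\mathcal P$ generically, hence everywhere. So $\Phi$ is tensoring with a line bundle, which is trivial because $\Phi\mathcal O\cong\mathcal O$. ∎

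### Affine reflections

Let $W_{\rm ext}=W\ltimes X^*(T)$, with simple reflections $S_{\rm aff}$ and length-zero subgroup $\Omega$. Its braid group $\mathbb B$ has generators $T_w$, with $T_wT_{w'}=T_{ww'}$ when lengths add. We use two standard facts.

1. *Bernstein presentation* (see [MR, §2.2]). The group $\mathbb B$ is generated by the finite $T_s$ and the $\theta_\lambda$. The relations are the finite braid relations, $\theta_\lambda\theta_\mu=\theta_{\lambda+\mu}$, and
$$T_s\theta_\lambda=\theta_\lambda T_s\ \text{ if }\langle\lambda,\alpha^\vee\rangle=0,\qquad \theta_\lambda=T_s\theta_{s\lambda}T_s\ \text{ if }\langle\lambda,\alpha^\vee\rangle=1 .$$
For dominant $\lambda$, we have $\theta_\lambda=T_{t_\lambda}$, where $t_\lambda$ is the translation.
2. For each $s\in S_{\rm aff}$, we have $T_s=bT_{s'}b^{-1}$ for some $b\in\mathbb B$ and some finite simple reflection $s'$ [R, Lemma 6.1.2].

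Our functors satisfy these relations. The commutation relation holds because $\mathcal O(\lambda)$ then comes from $X_s$, and the last relation is (3). So $\mathbb B$ acts on $D$, up to isomorphism of functors.

For a non-finite $s\in S_{\rm aff}$, choose $b,s'$ as in fact 2 and put $R_s=bR_{s'}b^{-1}$. Then the triangles (2), the self-adjointness of $R_s$ and the isomorphism $T_sR_s\cong R_s$ hold for all $s\in S_{\rm aff}$.

## 4. Proof of Theorem C

Let $\mathcal F\subset D$ be the smallest class of objects that contains all $T_w\mathcal O$, $w\in W_{\rm ext}$, and is closed under isomorphisms, extensions, direct summands and the shift $[1]$.

**Lemma 3.** *The class $\mathcal F$ is stable under all $T_w$ and all $R_s$, $s\in S_{\rm aff}$. In particular, it is stable under $\theta_\lambda$ for dominant $\lambda$.*

*Proof.* Stability under $T_\omega$, $\omega\in\Omega$, is clear. By (2), it remains to show that $T_sT_w\mathcal O\in\mathcal F$. This is clear if $sw>w$.

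Otherwise put $F=T_{sw}\mathcal O$. Both $F$ and $T_sF=T_w\mathcal O$ lie in $\mathcal F$, so $R_sF$ does too. Applying $T_s$ to the first triangle in (2) gives a triangle $T_sF\to R_sF\to T_s^2F\to$. Hence $T_s^2F\in\mathcal F$. ∎

The next proposition is a coherent analogue of the fact that the Soergel bimodule of the longest element is a summand of a Bott–Samelson bimodule.

**Proposition 4.** *Let $s_r\cdots s_1$ be a reduced expression for the longest element of $W$. For every $F\in D$, the object $\pi^*\pi_*F$ is a direct summand of $R_{s_r}\cdots R_{s_1}F$. Hence $\pi^*\pi_*\mathcal F\subset\mathcal F$.*

*Proof.* Let $t:\pi_*\mathcal O\to\mathcal O_V$ and $t_s:\pi_{s*}\mathcal O\to\mathcal O_{X_s}$ be the traces given by (1). Let $\iota:\mathcal O_V\to\pi_*\mathcal O$ be the unit. Let $\partial_s\in\operatorname{End}(\pi_*\mathcal O)$ be the direct image on $V$ of the composite
$$\pi_{s*}\mathcal O\xrightarrow{t_s}\mathcal O_{X_s}\to\pi_{s*}\mathcal O .$$
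We first claim that
$$\partial_{s_r}\cdots\partial_{s_1}=\iota\circ t.\tag{4}$$

At the generic point of $V$,
$$\partial_sf=f/j_\alpha+s(f/j_\alpha),\qquad t(f)=\sum_{w\in W}w(f/j).$$
There (4) is Demazure's identity for divided differences or for their multiplicative version [De1, De2]. That identity holds over $\mathbb Z$ with $j$ inverted, hence in every characteristic. So it suffices to show that $\operatorname{End}(\pi_*\mathcal O)$ is torsion-free over $k[V]$.

Stratify $X\times_VX$ by the relative position of the two Borel subgroups. The stratum of $w$ is
$$G\times^{B\cap wBw^{-1}}(V_B\cap wV_B).$$
It is irreducible of dimension $\dim V$ and dominates $V$. Thus $X\times_VX$ is a local complete intersection, the fibre product is Tor-independent, and all its associated points lie over the generic point of $V$. By (1) and base change,
$$\operatorname{End}(\pi_*\mathcal O)=H^0(X,\pi^*\pi_*\mathcal O)=\Gamma(X\times_VX,\mathcal O).$$
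This is torsion-free, which proves (4).

Now put $M=\pi_*F$. For $c\in\operatorname{End}(\pi^*M)$, write $\tilde c:M\to M\otimes\pi_*\mathcal O$ for its adjoint. Let $c_0$ be the composite of adjunction maps
$$\pi^*M\to F\to\pi^!M\cong\pi^*M .$$
The triangle identities give $(1\otimes t)\tilde c_0=\mathrm{id}_M$.

Suppose that $c$ factors through an object $F'$. Let $M_s$ be the pullback of $M$ to $X_s$, and let $c'$ be the result of applying $\pi_s^*$ to
$$M_s\to\pi_{s*}\pi_s^*M_s\xrightarrow{\pi_{s*}c}\pi_{s*}\pi_s^*M_s\xrightarrow{1\otimes t_s}M_s .$$
Then $c'$ factors through $R_sF'$, and $\tilde c'=(1\otimes\partial_s)\tilde c$.

Start with $c_0$ and apply this construction for $s_1,\dots,s_r$. We obtain an endomorphism $c_r$ factoring through $R_{s_r}\cdots R_{s_1}F$. By (4),
$$\tilde c_r=(1\otimes\iota t)\tilde c_0=1\otimes\iota .$$
Hence $c_r$ is the identity of $\pi^*M$. ∎

**Proof of C(1).** Let $m$ be the largest integer such that $H^m(X,\mathcal O(\lambda))\ne0$ for some dominant $\lambda$. It exists, and $0\le m\le\dim\mathcal B$.

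Each $w\in W_{\rm ext}$ lies in $Wt_\mu W$ for some dominant $\mu$. So $T_w=b\theta_\mu b'$, where $b,b'$ are words in the finite $T_s^{\pm1}$. By Lemma 1, $R\Gamma(T_w\mathcal O)\cong R\Gamma(\mathcal O(\mu))$. Therefore
$$H^{>m}(X,F)=0\quad\text{for all }F\in\mathcal F.\tag{5}$$

Choose $\lambda$ attaining $m$. By Lemma 3 and Proposition 4, the object $F=\theta_\lambda\pi^*\pi_*\mathcal O(\lambda)$ lies in $\mathcal F$. The projection formula gives
$$R\Gamma(F)=R\Gamma(\mathcal O(\lambda))\otimes^L_{k[V]}R\Gamma(\mathcal O(\lambda)).$$
So $H^{2m}(X,F)$ is the tensor square of the nonzero finitely generated $k[V]$-module $H^m(X,\mathcal O(\lambda))$. It is nonzero by Nakayama's lemma. By (5), $2m\le m$, and so $m=0$.

For $V=\mathfrak g^*$, the variety $T^*\mathcal B$ is the zero fibre of the smooth map $X\to\mathfrak t^*$. The Koszul complex gives the vanishing there. ∎

**Proof of C(2).** Consider the objects
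$$E=R_{s_1}\cdots R_{s_n}T_\omega\mathcal O,\qquad s_i\in S_{\rm aff},\ \omega\in\Omega .$$
They lie in $\mathcal F$. For $F\in\mathcal F$ and $i>0$, self-adjointness, Lemma 3 and (5) give
$$\operatorname{Ext}^i(E,F)=H^i(X,T_{\omega^{-1}}R_{s_n}\cdots R_{s_1}F)=0.\tag{6}$$

By (5) and (6), neither $E\otimes\mathcal O(a\rho)$ nor $E^\vee\otimes\mathcal O(a\rho)$ has cohomology in positive degrees, for any $a\ge0$. By ampleness, both $E$ and $E^\vee$ lie in $D^{\le0}$. Hence $E$ is a vector bundle.

The thick subcategory generated by these objects is stable under every $R_s$. By (2) it is stable under every $T_s^{\pm1}$. It also contains every $T_\omega\mathcal O$. So it contains $b\mathcal O$ for all $b\in\mathbb B$, and in particular every $\mathcal O(\lambda)$.

Finitely many powers of a very ample line bundle generate $D$ [O, Theorem 4]. Hence some finite direct sum $\mathcal E$ of the objects $E$ generates $D$. By (6) it has no higher self-extensions. ∎

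## 5. Proof of Theorem A

Put $Y=\mathcal B_v\subset X$ and $A=\operatorname{End}(\mathcal E)$, a finite $k[V]$-algebra. Let $\mathfrak m\subset k[V]$ be the ideal of $v$, and let $S=\operatorname{Spec}R$ be smooth.

The bundle $\mathcal E\boxtimes\mathcal O_S$ is a tilting generator on $X\times S$, which is projective over the affine variety $V\times S$. By [HV, Theorem 7.6], it gives an equivalence
$$D^b\mathrm{Coh}(X\times S)\simeq D^b(\operatorname{mod}A\otimes R),$$
linear over $k[V]\otimes R$. Under it, complexes supported on $Y\times S$ correspond to complexes whose cohomology is killed by a power of $\mathfrak m$.

Let $J\subset A$ be the preimage of the radical of $A/\mathfrak mA$. Then $A/J$ is a product of finitely many matrix algebras over $k$, say $n$ of them. Dévissage on both sides gives
$$K'_i(Y\times S)\cong K'_i\big((A/J)\otimes R\big)\cong K_i(R)^{\oplus n}.$$
The inverse map is the external product with the classes in $K'_0(Y)$ of the $n$ simple $A/J$-modules. Taking $R=k$ shows that these classes form a basis of $K'_0(Y)$. This proves A(2).

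Since $X\times S$ is smooth, $K'_i(Y\times S)$ is its $K$-theory with supports in $Y\times S$. The Chern character is an isomorphism of ring spectra $KGL_{\mathbb Q}\cong\bigoplus_aH\mathbb Q\{a\}$ [CD1, §14.2]. So A(2) implies that the product map
$$CH_*(Y)_{\mathbb Q}\otimes H^*(S,\mathbb Q(*))\longrightarrow H^*_{Y\times S}(X\times S,\mathbb Q(*))\tag{7}$$
is bijective. Put $d=\dim X$. By duality and localisation, and because $Y$ is proper,
$$H^b_{Y\times S}(X\times S,\mathbb Q(a))=\operatorname{Hom}\big(M(S),M(Y)(a-d)[b-2d]\big).$$

We have $CH_i(Y)_{\mathbb Q}=\operatorname{Hom}(\mathbb Q\{i\},M(Y))$, and $CH_*(Y)_{\mathbb Q}$ has dimension $n$. Consider the evaluation map
$$\varphi:\bigoplus_iCH_i(Y)_{\mathbb Q}\otimes\mathbb Q\{i\}\longrightarrow M(Y).$$
The bijectivity of (7) says that $\varphi$ induces a bijection on morphisms from every $M(S)(a)[b]$ with $S$ smooth and affine. These objects generate $DM(k,\mathbb Q)$, so $\varphi$ is an isomorphism. This proves A(1). ∎

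## 6. Proof of Theorem B

We adapt the method of [DLP] and [E] so that it allows inseparable orbit maps. Put $\Lambda=\mathbb Z[1/p]$. With these coefficients we have localisation triangles, proper base change, and invariance of $M^c$ under universal homeomorphisms [CD2, EK].

Pure Tate motives are closed under direct summands, since $\Lambda$ is a principal ideal domain. They are closed under extensions, since $\operatorname{Hom}(\Lambda\{a\},\Lambda\{b\}[1])=0$.

We may assume that $G$ is simple and adjoint. Classical groups are covered by [J, Theorem 11.22], so let $G$ be exceptional. For a cocharacter $\tau$, write $\mathfrak g(\tau,i)$ for its weight spaces and $P(\tau)$ for its parabolic subgroup.

### Step 1: choosing representatives

We use two published results.

- In every characteristic, the Hesselink strata of the nilpotent cone are indexed by the Dynkin cocharacters $\tau$ of the corresponding complex group [CP]. The cocharacter $\tau$ is optimal, in Kempf's sense, for a general element of $\mathfrak g(\tau,2)$. The stratum meets $\mathfrak g(\tau,\ge2)$ in an open subset, and $G$-conjugate elements of this subset are $P(\tau)$-conjugate.
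- Under our hypothesis on $p$, the number of nilpotent orbits is the same as over $\mathbb C$ [HS, LS].

So each stratum is a single orbit.

By Bala–Carter theory over $\mathbb C$, we may take $\tau$ to be the Dynkin cocharacter of a distinguished orbit of a Levi subgroup $H$. Let $e$ be a general element of $\mathfrak h_2=\mathfrak h(\tau,2)$. Then $\tau$ is optimal for $e$ in $H$.

It is also optimal in $G$. Indeed, the optimal parabolic of $e$ in $G$ contains $Z(H)^\circ$. It therefore contains a maximal torus of $H$, and this torus contains an optimal cocharacter. Thus $e$ represents the orbit indexed by $\tau$, and $Pe$ is open in $\mathfrak g(\tau,\ge2)$, where $P=P(\tau)$.

Choose a cocharacter $\sigma$ with centraliser $H$, and put $y=n\tau+\sigma$ with $n\gg0$. Write $P(y)=LN\subset P$, where $L=Z_H(\tau)$ and $N$ is the unipotent radical. Then $\mathfrak g(y,2n)=\mathfrak h_2$. We claim that
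$$Le\text{ is open in }\mathfrak h_2,\qquad Ne=e+\mathfrak g(y,>2n).\tag{8}$$

Let $P_e$ be the reduced stabiliser. The map $P/P_e\to Pe$ is finite and bijective. It intertwines conjugation by $y(t)$ with the action of $t^{-2n}y(t)$, so it matches fixed loci and attracting sets.

In the smooth variety $P/P_e$, a tangent space computation shows that the $L$-orbit of the base point is open in the fixed locus. It also shows that the $N$-orbit is open in the attracting set of the base point. That attracting set is an affine space, so the unipotent orbit is closed in it as well. This proves (8).

### Step 2: reduction to $\mathfrak h_2$

Fix a maximal torus and a Borel subgroup $T\subset B_L\subset L$. For a $B_L$-stable subspace $U\subset\mathfrak h_2$, put
$$Y_U=\{lB_L\in L/B_L: e\in lU\}.$$
Each $P(y)$-orbit on $\mathcal B$ contains a Borel subgroup $B'\supset B_L$. Let $C$ be the intersection of this orbit with $\mathcal B_e$, and put $U=\mathfrak h_2\cap\mathfrak b'$. Consider
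$$\tilde C=\{(u,lB_L)\in N\times L/B_L:u^{-1}e\in l\mathfrak b'\}.$$
The map $\tilde C\to C$ is a bundle of affine spaces with fibre $N\cap B'$.

The subspace $l\mathfrak b'$ is graded by $y$. So $(u,lB_L)\mapsto(u^{-1}e-e,lB_L)$ maps $\tilde C$ to the vector bundle over $Y_U$ with fibres $\mathfrak g(y,>2n)\cap l\mathfrak b'$. By (8), this map is a base change of $N\to Ne$.

The map $N\to Ne$ is a torsor under the reduced stabiliser $N_e$, followed by a universal homeomorphism. The group $N_e$ is unipotent, and it is connected because $y$ contracts it. Hence
$$M^c(C)\cong M(Y_U)\{a\}\quad\text{for some }a.\tag{9}$$

So $M(\mathcal B_e)$ is an iterated extension of such motives, and it suffices to show that each $M(Y_U)$ is pure Tate. The variety $Y_U$ is a product over the simple factors of $H$. We may therefore assume that $H$ is simple and adjoint.

### Step 3: classical factors

Here $p$ is good for $H$, so $[\mathfrak l,e]=\mathfrak h_2$ and the varieties $Y_U$ are smooth and projective [J, §5]. Apply (9) to $H$ itself, with $y=\tau$. The resulting extensions split, because $\operatorname{Hom}(M_1,M_2[1])=0$ for Chow motives $M_1,M_2$.

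So a twist of $M(Y_U)$ is a direct summand of the motive of a Springer fibre of $H$. That fibre has an affine paving, so $M(Y_U)$ is pure Tate.

### Step 4: exceptional factors

Let $\Gamma$ be the set of $B_L$-stable subspaces of $\mathfrak h_2$ over $\mathbb C$. For $U\in\Gamma$ with stabiliser $P_U\subset L$, put
$$\delta(U)=\dim L/P_U-\dim\mathfrak h_2/U .$$
Join $U$ and $U'$ by an edge if there is a chain $U''\subset U\subset U'$ in $\Gamma$, with successive codimensions one, and a minimal parabolic $P'\supsetneq B_L$ that stabilises $U''$ and $U'$ but not $U$.

It is proved in [DLP] that $\mathfrak h_2$ is *good* (see also [E, §2]). This means that each $U\in\Gamma$ either is contained in some $U'$ with $\delta(U')<0$, or lies in the same connected component as some $U'$ with $\delta(U')\le0$. All these subspaces are spanned by root vectors, so the subspaces and parabolics can be reduced modulo $p$.

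The orbit of $e$ is dense in $\mathfrak h_2$. Counting dimensions for $L\times^{P_U}U\to\mathfrak h_2$ shows that $Y_U$ is empty if $\delta(U)<0$. If $\delta(U)=0$, it is a finite disjoint union of flag varieties $P_U/B_L$. So every component of $\Gamma$ contains a $U$ for which $M(Y_U)$ is pure Tate.

Consider an edge as above. The module $U'/U''$ is the standard representation of the rank-one subgroup of $P'$, in every characteristic. Let $\mathcal W$ be the associated rank-two bundle on $L/P'$, so that $L/B_L=\mathbb P(\mathcal W)$. Then $Y_{U'}$ and $Y_{U''}$ are projective line bundles over closed subvarieties $Y'\supset Y''$ of $L/P'$.

The element $e$ gives a section of $\mathcal W$ over $Y'$ with zero locus $Y''$. The variety $Y_U$ is the pullback, along this section, of the blow-up of $\mathcal W$ in its zero section. The relative blow-up formula and proper base change give $M(Y_U)\cong M(Y')\oplus M(Y'')\{1\}$, with no smoothness assumption on $Y'$ or $Y''$. Consequently,
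$$M(Y_U)\oplus M(Y_U)\{1\}\cong M(Y_{U'})\oplus M(Y_{U''})\{1\}.\tag{10}$$

For a motive $M$, put $C_i(M)=\operatorname{Hom}(\Lambda\{i\},M)$. Say that $M$ has property $\mathsf P_a$ if $\bigoplus_{i\ge a}C_i(M)$ is free of finite rank and the evaluation map
$$\bigoplus_{i\ge a}C_i(M)\otimes\Lambda\{i\}\to M$$
induces bijections on $\operatorname{Hom}(M(S)(a)[b],-)$, for all smooth $S$ and all $b$. This property behaves as follows.

- A direct sum has $\mathsf P_a$ if and only if both summands do.
- $M\{1\}$ has $\mathsf P_{a+1}$ if and only if $M$ has $\mathsf P_a$.
- Pure Tate motives have every $\mathsf P_a$.
- For proper $Y$, the motive $M(Y)$ has $\mathsf P_a$ when $a>\dim Y$, because the relevant higher Chow groups vanish.
- If $M(Y)$ has $\mathsf P_0$, it is pure Tate, because the $M(S)$ generate effective motives.

We prove by induction on $c$ that $M(Y_U)$ has $\mathsf P_{\dim U-c}$ for every $U\in\Gamma$. This holds for $c\ll0$.

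Assume it for $c-1$. Applying $\mathsf P_{\dim U+1-c}$ to (10) shows that the assertion for $(U,c)$ is equivalent to the assertion for $(U',c)$. It holds at one vertex of each component of $\Gamma$, hence at all vertices.

Taking $c=\dim U$ shows that every $M(Y_U)$ is pure Tate. This proves Theorem B. ∎

## References

- [BM] R. Bezrukavnikov, I. Mirković, *Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution*, Ann. of Math. 178 (2013).
- [BMR] R. Bezrukavnikov, I. Mirković, D. Rumynin, *Localization of modules for a semisimple Lie algebra in prime characteristic*, Ann. of Math. 167 (2008).
- [BR] R. Bezrukavnikov, S. Riche, *Affine braid group actions on derived categories of Springer resolutions*, arXiv:1101.3702.
- [CD1] D.-C. Cisinski, F. Déglise, *Triangulated categories of mixed motives*, Springer, 2019.
- [CD2] D.-C. Cisinski, F. Déglise, *Integral mixed motives in equal characteristic*, Doc. Math., Extra Volume (2015).
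- [CP] M. Clarke, A. Premet, *The Hesselink stratification of nullcones and base change*, Invent. Math. 191 (2013).
- [De1] M. Demazure, *Invariants symétriques entiers des groupes de Weyl et torsion*, Invent. Math. 21 (1973).
- [De2] M. Demazure, *Désingularisation des variétés de Schubert généralisées*, Ann. Sci. ÉNS 7 (1974).
- [DLP] C. De Concini, G. Lusztig, C. Procesi, *Homology of the zero-set of a nilpotent vector field on a flag manifold*, J. Amer. Math. Soc. 1 (1988).
- [Do] C. Dodd, *Equivariant coherent sheaves, Soergel bimodules, and categorification of affine Hecke algebras*, arXiv:1108.4028.
- [E] J. N. Eberhardt, *Springer motives*, arXiv:1812.04796.
- [EK] E. Elmanto, A. Khan, *Perfection in motivic homotopy theory*, Proc. London Math. Soc. 120 (2020).
- [ES] J. N. Eberhardt, C. Stroppel, *Motivic Springer theory*, arXiv:2109.00305.
- [HS] D. Holt, N. Spaltenstein, *Nilpotent orbits of exceptional Lie algebras over algebraically closed fields of bad characteristic*, J. Austral. Math. Soc. 38 (1985).
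- [Hu] D. Huybrechts, *Fourier–Mukai transforms in algebraic geometry*, Oxford, 2006.
- [HV] L. Hille, M. Van den Bergh, *Fourier–Mukai transforms*, in *Handbook of tilting theory*, Cambridge, 2007.
- [J] J. C. Jantzen, *Nilpotent orbits in representation theory*, in *Lie theory*, Birkhäuser, 2004.
- [KLT] S. Kumar, N. Lauritzen, J. F. Thomsen, *Frobenius splitting of cotangent bundles of flag varieties*, Invent. Math. 136 (1999).
- [L] G. Lusztig, *Unipotent elements in small characteristic*, Transform. Groups 10 (2005).
- [LS] M. Liebeck, G. Seitz, *Unipotent and nilpotent classes in simple algebraic groups and Lie algebras*, AMS, 2012.
- [MR] C. Mautner, S. Riche, *On the exotic t-structure in positive characteristic*, arXiv:1412.6818.
- [O] D. Orlov, *Remarks on generators and dimensions of triangulated categories*, Mosc. Math. J. 9 (2009).
- [R] S. Riche, *Koszul duality and modular representations of semisimple Lie algebras*, Duke Math. J. 154 (2010).
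- [S] T. A. Springer, *A purity result for fixed point varieties in flag manifolds*, J. Fac. Sci. Univ. Tokyo 31 (1984).
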